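\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\p}{\partial}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\sa}{\mathsf a}
\newcommand{\sC}{\mathsf C}
\newcommand{\sK}{\mathsf K}
\newcommand{\sM}{\mathsf M}
\newcommand{\fw}{\mathfrak w}
\newcommand{\bB}{\mathbf B}
\newcommand{\bH}{\mathbf H}
\newcommand{\bv}{\mathbf v}
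\newcommand{\bn}{\mathbf n}
\newcommand{\ff}{\mathbf f}

\begin{document}

\title[Global stability of the theta-pinch]{Global Stability of the Theta-Pinch in 3D Compressible Non-Resistive MHD: Total Pressure and a Free Plasma--Vacuum Interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global well-posedness and nonlinear stability for the three-dimensional plasma--vacuum interface problem of compressible viscous, non-resistive MHD near a periodic theta-pinch. The cross-section and the pressure profile are arbitrary, the magnetic field is tangent to the interface, and there is neither surface tension nor gravity. The perturbation is a small smooth displacement, without symmetry, together with a small velocity carrying no momentum or axial angular momentum. The main difficulty is that the interface has no restoring force in the $x_3$-independent sector, while a boundary layer of thickness $t^{-1/2}$ forms along it. We use the exact total pressure, whose damping on the torus was found by Li, Li, Wu and Xu. After a viscous correction, it solves an elliptic transmission problem across the interface in which the magnetic tension appears only quadratically. The total pressure and the vacuum field therefore relax as fast as the velocity gradient. The solution converges to an area-preserving rearrangement of the pinch. The density and the magnetic field relax along particle paths at the rate $t^{-3/4}$ in $L^2$, and this rate is optimal.
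\end{abstract}
\maketitle

\section{Introduction}

\subsection{The system and the equilibrium}
In magnetic confinement, a plasma is held by the pressure of a magnetic field in the surrounding vacuum. We consider a plasma column $\Omega(t)$ in $\cC=\mathbb R^2\times\mathbb T$, $\mathbb T=\mathbb R/\mathbb Z$, with free boundary $\Gamma(t)$, outer unit normal $\bn$ and exterior $V(t)$. The plasma is viscous and perfectly conducting:
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\p_t\rho+\dv(\rho\bv)=0,\\
&\rho(\p_t\bv+\bv\cdot\nabla\bv)+\nabla\big(P(\rho)+\tfrac12|\bB|^2\big)=\dv S(\bv)+\bB\cdot\nabla\bB,\\
&\p_t\bB+\bv\cdot\nabla\bB-\bB\cdot\nabla\bv+\bB\dv\bv=0,\qquad \dv\bB=0
\end{aligned}\right.\qquad\text{in }\Omega(t).
\end{equation}
Here $S(\bv)=\mu(\nabla\bv+\nabla\bv^\top)+\lambda\dv\bv\,I$, with $\mu>0$ and $2\mu+3\lambda\ge0$. We put $\nu=2\mu+\lambda$. The pressure law is smooth, with $P'>0$. The vacuum field is a finite-energy perturbation of an applied field $he_3$, $h\ne0$:
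\begin{equation}\label{vac}
\curl\bH=0,\quad \dv\bH=0\quad\text{in }V(t),\qquad \bH-he_3\in L^2(V(t)).
\end{equation}
The interface moves with the fluid, and
\begin{equation}\label{bc}
\bB\cdot\bn=\bH\cdot\bn=0,\qquad S(\bv)\bn=\big(P(\rho)+\tfrac12|\bB|^2-\tfrac12|\bH|^2\big)\bn\qquad\text{on }\Gamma(t).
\end{equation}

Let $D\subset\mathbb R^2$ be a smooth, bounded, simply connected domain. Set $\Omega=D\times\mathbb T$, $\Gamma=\p\Omega$, $V=\cC\setminus\overline\Omega$, and write $y=(y_h,y_3)$. If $\varrho,b\in C^\infty(\overline D)$ satisfy
\begin{equation}\label{pinch}
\varrho>0,\qquad b\ne0,\qquad P(\varrho)+\tfrac12b^2=\tfrac12h^2\qquad\text{on }\overline D,
\end{equation}
then $(\rho,\bv,\bB,\bH)=(\varrho,0,be_3,he_3)$ is a steady solution, called a \emph{theta-pinch}.

As in the energy principle \cite{BFKK}, we perturb it by a displacement that carries the mass and the magnetic flux along. Given $\eta_0,u_0:\Omega\to\mathbb R^3$, let $X_0=y+\eta_0$, $J_0=\det\nabla X_0$, and
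\begin{equation}\label{data}
\Omega(0)=X_0(\Omega),\qquad (\rho,\bv,\bB)|_{t=0}\circ X_0=\big(\varrho/J_0,\ u_0,\ b\,\p_3X_0/J_0\big).
\end{equation}
With $v\wedge v'=v_1v_2'-v_2v_1'$, we assume
\begin{equation}\label{mom}
\int_\Omega\varrho u_0\,dy=0,\qquad \int_\Omega\varrho\,X_0\wedge u_0\,dy=0.
\end{equation}
These integrals are conserved, so \eqref{mom} is necessary for relaxation to rest.

Let $X=y+\eta$ be the flow of $\bv$ starting from $X_0$, and put $u=\p_t\eta$ and $J=\det\nabla X$. From now on $\rho$ and $\bB$ are regarded as functions of $(t,y)$. Then $\rho=\varrho/J$ and $\bB=b\,\p_3X/J$, and the excess total pressure is
\begin{equation}\label{defq}
q=P(\rho)+\tfrac12|\bB|^2-\tfrac12h^2.
\end{equation}
We call the data \emph{compatible} if the stress condition in \eqref{bc} and all its time derivatives, computed from the equations, hold at $t=0$. We write $\jt=1+t$.

\subsection{Main results}
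\begin{thm}\label{thm1}
For every theta-pinch \eqref{pinch} there are $\eps_0,C>0$ with the following property. Let $\eta_0,u_0\in C^\infty(\overline\Omega)$ be compatible data satisfying \eqref{mom} and
\[
\eps:=\|(\eta_0,u_0)\|_{H^{100}(\Omega)}\le\eps_0 .
\]
Then \eqref{mhd}--\eqref{bc}, \eqref{data} has a unique global smooth solution. For all $t\ge0$,
\begin{gather}
\|(\eta,u)(t)\|_{W^{1,\infty}(\Omega)}+\|\eta(t)\|_{C^4(\Gamma)}\le C\eps,\label{r1}\\
\|(\rho-\varrho,\,u,\,\bB-be_3)(t)\|_{L^2(\Omega)}+\|\bH(t)-he_3\|_{L^2(V(t))}\le C\eps\jt^{-3/4},\label{r2}\\
\int_t^\infty\Big(\|(u,q)\|_{H^1(\Omega)}^2+\|\bH-he_3\|^2_{L^2(V(\tau))}\Big)d\tau\le C\eps^2\jt^{-3/2}.\label{r3}
\end{gather}
Moreover, there is a bi-Lipschitz map $X_\infty(y)=(\Phi(y_h),\,y_3+\Psi(y_h))$ with $\det\nabla\Phi=1$ such that
\begin{equation}\label{r4}
\|X(t)-X_\infty\|_{H^1(\Omega)\cap L^\infty(\Omega)}+\|X(t)-X_\infty\|_{C^4(\Gamma)}\le C\eps\jt^{-1/4}.
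\end{equation}
\end{thm}

Let $n$ be the outer unit normal of $\Gamma$. Define $\ell_0$ on $\Gamma$ by requiring that $\ell_0\cdot n=1$ and that $(\nabla X_0)\ell_0$ be normal to $\Gamma(0)$.

\begin{thm}\label{thm2}
In the setting of Theorem \ref{thm1}, suppose that $\p_3\ell_0\not\equiv0$. Then there is $c>0$, depending on the data, such that for all $t\ge0$,
\[
\|(\rho-\varrho,\bB-be_3)(t)\|_{L^2}\ge c\jt^{-3/4},\qquad c\jt^{1/4}\le\|\eta(t)\|_{H^2}\le C\eps\jt^{1/4}.
\]
\end{thm}

We make three comments.

First, only the perturbation is small. The equilibrium may be far from circular and far from constant. The field jumps across $\Gamma$, and it may reverse its direction there.

Second, the limit is the theta-pinch with cross-section $\Phi(D)$ and profile $(\varrho,b)\circ\Phi^{-1}$. Every smooth area-preserving rearrangement of a pinch is again a pinch, so one cannot ask for a return to the original state.

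Third, by Theorem \ref{thm2}, no amount of smoothness of the data improves \eqref{r2}. The Lipschitz norm in \eqref{r1} also cannot be replaced by the $H^2$ norm.

\subsection{Background}
The theta-pinch is one of the basic confinement configurations. Its linearized potential energy is nonnegative, with an infinite-dimensional kernel; see \cite{Fr}. By contrast, Bian, Guo and Tice \cite{BGT} proved linear instability of the $z$-pinch, with or without viscosity. Bian \cite{Bi} derives nonlinear instability of plasma columns from the presence of a growing linear mode.

For ideal MHD with non-collinear fields, the plasma--vacuum problem is locally well posed by work of Secchi and Trakhinin \cite{ST} and of Sun, Wang and Zhang \cite{SWZ}. The closest global results concern incompressible fluids. Solonnikov and Frolova \cite{SF} treat viscous and resistive flow near the zero field. Wang \cite{Wa} treats the viscous non-resistive plasma--plasma interface with a transversal field. Wang and Xin \cite{WX} treat the inviscid resistive plasma--vacuum interface with surface tension and a transversal field, and they point out that their analysis does not apply to a tangential one. Cai \cite{Ca} recently proved global stability for the two-dimensional ideal plasma--vacuum problem with a strong background field. For large data, viscous non-resistive free surfaces can develop splash singularities \cite{HLZ}. We know of no earlier global stability theorem for a three-dimensional non-resistive plasma confined by a vacuum field, whether compressible or not.

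On fixed domains, non-resistive stability has been obtained from transversality \cite{TW}, from a Diophantine condition \cite{WZ}, or from symmetry \cite{PZZ}. Our starting point is the paper of Li, Li, Wu and Xu \cite{LLWX} on symmetric compressible perturbations of $e_3$ on $\mathbb T^3$. They observed that the exact total pressure is damped even where the density and the field are not. They combined this with an average--oscillation splitting and a top-order energy that is allowed to grow. We take these three ideas from them.

We also use the effective viscous flux of Hoff \cite{Ho}, the two-tier energy method of Guo and Tice \cite{GT}, the Lagrangian formulation and the displacement multiplier of \cite{TW,Wa}, and conormal spaces as in \cite{Gu,MR}. Boundary layers that form as $t\to\infty$ were found for the Stokes-transport system by Dalibard, Guillod and Leblond \cite{DGL}.

\subsection{The degeneracy of a tangential field}
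Write
\[
\overline f=\int_{\mathbb T}f\,dy_3,\qquad \widetilde f=f-\overline f .
\]
Magnetic tension controls $\p_3\eta$, and hence $\widetilde\eta$. It does not control $\overline\eta$, which contains the shape of the cross-section. Thus the coefficients of the Lagrangian system and of the vacuum problem do not return to their equilibrium values. A term such as $q\nabla\overline\eta$ is small, but it decays no faster than $q$.

A transversal field also damps normal derivatives, and this leads to the almost exponential decay in \cite{Wa}. A tangential field does not, and here second normal derivatives of $\eta$ grow.

\subsection{The total pressure across the interface}
In the time-averaged sense defined below, $\rho-\varrho$ and $\bB-be_3$ decay like $t^{-3/4}$, whereas $\nabla u$ decays like $t^{-5/4}$. The proof depends on placing $q$ and $\bH-he_3$ in the faster class.

\medskip\noindent\textbf{(i) Continuity.} Let $G=q-\nu\dv\bv+r$ in the plasma and $G=\frac12(|\bH|^2-h^2)$ in the vacuum. For a suitable $r$, linear in tangential derivatives of the velocity, \eqref{bc} makes $G$ continuous across $\Gamma(t)$.

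\medskip\noindent\textbf{(ii) A transmission problem.} Write the magnetic field on both sides as $\beta(e_3+w)$, with $\beta=b$ in the plasma and $\beta=h$ in the vacuum. Since $\beta$ is constant on field lines, $w$ is divergence free on all of $\cC$. Force balance reads
\[
\beta^{-2}\nabla G=(e_3+w)\cdot\nabla w+\text{velocity terms}.
\]
Taking the divergence removes the linear part of the tension. This bounds $G$ in $H^1$ by the viscous dissipation and quadratic terms. The vacuum field is then recovered from $G$.

\medskip\noindent\textbf{(iii) Damping.} Along particle paths,
\begin{equation}\label{damp}
\p_tq+d\,q=d\,(G-r)+b^2J^{-2}\p_3X\cdot\p_3u,\qquad d=\frac{\rho P'(\rho)+|\bB|^2}{\nu}.
\end{equation}
This transfers the decay of $G$ to $q$. At the constant state of \cite{LLWX}, $d$ is their damping rate $2/\nu$.

\subsection{The oscillatory sector}
Once the total pressure is known to decay quickly, the momentum equation reduces to
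\[
\mu\Delta_h\p_t\eta+\sM\p_3^2\eta=\text{remainder},\qquad \Delta_h=\p_1^2+\p_2^2,
\]
where $\sM$ is a positive diagonal matrix. The Neumann data of $\p_t\eta$ are integrable in time. Hence $\p_n\widetilde\eta$ converges on $\Gamma$, in general to a nonzero limit, although $\widetilde\eta\to0$. This suggests a layer of width and amplitude $t^{-1/2}$, and explains the exponents in Theorem \ref{thm2}. It also suggests that $\|\nabla u\|_{L^\infty}$ is of size $t^{-1}$. We therefore bound $\nabla\widetilde\eta$ by interpolating between a decaying norm and a growing one, and we integrate only $\nabla\overline u$ in time.

\subsection{Weighted energy functionals}
Near $\Gamma$ we use coordinates $(s,z,y_3)$, where $s$ is counterclockwise arclength on $\p D$ and $z$ is the signed distance, negative in $\Omega$. Let $\zeta(y_h)$ be smooth, equal to $z$ in a fixed collar, nonzero off $\p D$, and constant far away. Extend $n$ by $n=\nabla\zeta$, and set
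\[
Z_1=\zeta\p_1,\qquad Z_2=\zeta\p_2,\qquad Z_3=\p_3,\qquad Z_4=n_1\p_2-n_2\p_1 .
\]
We write $Z^\alpha$ for a product of $|\alpha|$ of these fields, and define
\begin{gather*}
\|f\|_k^2=\sum_{|\alpha|\le k}\|Z^\alpha f\|_{L^2}^2,\qquad \|f\|_{1,k}=\|(f,\nabla f)\|_k,\qquad \|f\|_{L^\infty_k}=\sum_{|\alpha|\le k}\|Z^\alpha f\|_{L^\infty},\\
\|f\|_{*,k}=\|f\|_k+\sum_{|\alpha|\le k}\sup_z\|Z^\alpha f(\cdot,z,\cdot)\|_{L^2(ds\,dy_3)} .
\end{gather*}
The supremum is over the collar. These norms are taken on $\Omega$, unless $V$ or $\cC$ is indicated; on $\cC$ they are computed on each side separately. On $\Gamma$, $|\cdot|_r$ is the $H^r$ norm, $|\cdot|_\infty$ is the supremum norm, $\langle\cdot,\cdot\rangle$ is the $L^2$ product, and $\p=(\p_s,\p_3)$.

For a function $g$ on $[0,T]$, decay at the rate $t^{-\sigma}$ on average is measured by
\[
[g]_\sigma=\sup_{j\ge0}2^{j(\sigma-1/2)}\|g\|_{L^2([2^j-1,\,2^{j+1}-1]\cap[0,T])}.
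\]
Let $N=Z_4X\times Z_3X$, which is normal to $\Gamma(t)$. The energy and the dissipation are
\[
\cE_k=\|(u,u_t,q,\p_3\eta)\|_k^2+\|u_{tt}\|_1^2+|N_3|_{k-1/2}^2,\qquad
\cD_k=\|(u,u_t)\|_{1,k}^2+\|u_{tt}\|_{1,1}^2 .
\]
The term with $N_3$ represents the vacuum energy. We set $E_{total}(T)=E_0+E_1+E_2+E_3$, where
\begin{equation}\label{funct}
\begin{aligned}
E_0&=\sup_{t\le T}\big(\|\eta\|_{1,11}+\|\nabla\eta\|_{*,9}+\|u\|_{1,5}+\|\nabla u\|_{L^\infty_1}\big),\\
E_1&=\sup_{t\le T}\jt^{1/2}\big(\|q\|_{1,10}+\|\p_3\eta\|_{L^\infty_1}\big),\\
E_2&=\big[\|\nabla^2u\|_9\big]_{3/4},\qquad
E_3=\sup_{t\le T}\jt^{3/4}\cE_5^{1/2}+\big[\cD_5^{1/2}\big]_{5/4}.
\end{aligned}
\end{equation}
Sharp decay is propagated at order $5$ and polynomial growth at order $95$. Interpolation then gives the rate $7/6$ at order $11$, which suffices for the boundary layer. No attempt is made to minimize these orders.

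\begin{rem}
The $j$-th compatibility condition prescribes $\p_n^{2j+1}u_0$ on $\Gamma$ in terms of $\eta_0$ and lower normal derivatives of $u_0$. Condition \eqref{mom} can be met by changing $u_0$ in the interior. Thus every sufficiently small smooth $\eta_0$ occurs in Theorem \ref{thm1}, and the hypothesis of Theorem \ref{thm2} holds for an open dense set of them.
\end{rem}

\begin{rem}
The field lines of \eqref{data} close after one period, as those of the pinch do. The flow preserves this property. We make no claim about initial fields with a different topology.
\end{rem}

\subsection{Organization}
Section \ref{pre} contains the Lagrangian equations, the calculus inequalities and the local theory. The a priori estimates occupy Section \ref{apr}, beginning with the total pressure in Lemma \ref{Lp}. Both theorems are proved in Section \ref{clo}. Implicit constants depend only on the equilibrium, $P$, $\mu$ and $\lambda$.

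\section{Preliminaries}\label{pre}

The letter $F$ denotes a smooth function of $y_h$ and of the displayed arguments, which may change from line to line. We write $F_0$ if it vanishes when these arguments do.

Let $\chi(z)$ be a cutoff supported in the collar and equal to $1$ near $\Gamma$. Extend $\eta$ to $V$ as $\chi(z)\eta(s,-z,y_3)$. This extension is continuous across $\Gamma$, commutes with $\p_t$ and $\p_3$, and is bounded in all the norms above. If $\|\eta\|_{W^{1,\infty}}$ is small, $X$ is a bi-Lipschitz map of $\cC$. Put
\[
\sC=\operatorname{cof}\nabla X,\qquad \sa=J^{-1}\sC^\top\sC,\qquad \nabla_x=J^{-1}\sC\nabla .
\]
Then $N=\sC n$. A subscript $x$ always indicates Eulerian derivatives.

The $L^2$ condition in \eqref{vac} forces both circulations of $\bH-he_3$ to vanish, so $\bH=h(e_3+\nabla_x\varphi)$. Define
\[
w=J^{-1}\p_3X-e_3\ \text{ in }\Omega,\qquad w=\nabla_x\varphi\ \text{ in }V,\qquad \fw=\sC^\top w,\qquad p=\tfrac12(|\bH|^2-h^2).
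\]
Write $S_x(u)\sC=\mathbb A(\nabla\eta)\nabla u$; the form $\mathbb A\nabla v:\nabla v'$ is symmetric. The problem becomes
\begin{gather}
\varrho u_t=\dv\Sigma,\quad \Sigma=\mathbb A\nabla u-q\sC+b^2w\otimes e_3\quad\text{in }\Omega,\qquad \Sigma n=-pN\quad\text{on }\Gamma,\label{lag}\\
\int_V\sa\nabla\varphi\cdot\nabla\phi=\int_\Gamma N_3\,\phi\qquad\text{whenever }\nabla\phi\in L^2(V).\label{phi}
\end{gather}
We have $\fw=e_3-\sC^\top e_3$ in $\Omega$ and $\fw=\sa\nabla\varphi$ in $V$. By Piola's identity and \eqref{phi},
\begin{equation}\label{divw}
\dv\fw=0\ \text{ in distributions on }\cC,\qquad \fw\cdot n=-N_3\ \text{ on both sides of }\Gamma .
\end{equation}
On $\Gamma$ let $m=\p_s(y+\overline\eta)\times e_3$. Using $N=\p_sX\times\p_3X$ and $\p_3\varphi=w\cdot\p_3X$, we find
\begin{equation}\label{geo}
\begin{gathered}
N-m=\p_s\widetilde\eta\times e_3+\p_sX\times\p_3\eta,\qquad N_3=-m\cdot\p_3\eta+\p_s\widetilde\eta\wedge\p_3\eta,\\
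p=h^2\p_3\varphi+h^2w\cdot(\tfrac12w-\p_3\eta).
\end{gathered}
\end{equation}
Traces of $w$ are always taken from the vacuum side.

In $\Omega$ let $U=(J-1,\p_3\eta)$, and put
\[
\varpi=\varrho P'(\varrho),\qquad \vartheta=\frac{b^2}{b^2+\varpi},\qquad \sK=\operatorname{diag}(1,1,1-\vartheta),\qquad \sM=b^2\sK .
\]
Taylor expansion and \eqref{pinch} give
\begin{equation}\label{exp}
\begin{aligned}
q&=-(b^2+\varpi)(J-1)+b^2\p_3\eta_3+F_0(U)U,\\
b^2w&=b^2\big(\p_3\eta-(J-1)e_3\big)+F_0(U)U=\sM\p_3\eta+\vartheta qe_3+F_0(U)U .
\end{aligned}
\end{equation}
In particular, near zero, $U$ and $(q,\p_3\eta)$ are smooth functions of each other. Differentiating \eqref{defq} gives
\begin{equation}\label{qt}
\begin{aligned}
q_t&=-\big(\rho P'(\rho)+|\bB|^2\big)\dv_xu+b^2J^{-2}\p_3X\cdot\p_3u\\
&=-(b^2+\varpi)\,\sK:\nabla u+F_0(\nabla\eta)\nabla u .
\end{aligned}
\end{equation}

The fields $Z_i$ commute with $\p_3$ and can be integrated by parts without boundary terms. The operator $\nabla-n\p_n$ is a combination of them, and $[Z^\alpha,\nabla]$ is a combination of the $Z^{\gamma}\nabla$ with $|\gamma|<|\alpha|$.

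\begin{lem}\label{calc}
The following hold on either side of $\Gamma$.
\begin{enumerate}
\item[(a)] If $|\alpha|+|\gamma|\le k$, then $\|Z^\alpha f\,Z^\gamma g\|_0\ls\|f\|_{L^\infty}\|g\|_k+\|g\|_{L^\infty}\|f\|_k$. For $f$ small in $L^\infty$, $\|F_0(f)\|_k\ls\|f\|_k$. If $k=(1-\theta)k_0+\theta k_1$ with $0\le\theta\le1$, then $\|f\|_k\ls\|f\|_{k_0}^{1-\theta}\|f\|_{k_1}^\theta$.
\item[(b)] $|f|_{k+1/2}+\|f\|_{k+1}\ls\|f\|_{1,k}$. For $k\ge2$, $\|f\|_{L^\infty_{k-2}}\ls\|f\|_{*,k}\ls\|f\|_k^{1/2}\|f\|_{1,k}^{1/2}$.
\item[(c)] For $k\ge4$, $\|fg\|_k\ls\|f\|_{*,k}\|g\|_k$. Both $\|\cdot\|_{*,k}$ and $\|\cdot\|_{1,k}$ are algebra norms, and $\|F_0(f)\|\ls\|f\|$ for $f$ small in either one.
\item[(d)] Every vector field satisfies $\|\ff\cdot n\|_{1,k}\ls\|\ff\|_{k+1}+\|\dv\ff\|_k$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) consists of the conormal Gagliardo--Nirenberg--Moser inequalities; see \cite{Gu,MR}. Away from $\Gamma$, the other statements are standard Sobolev inequalities. In the collar, (b) follows from the trace theorem, the one-dimensional Agmon inequality in $z$, and $H^2(\Gamma)\subset L^\infty$.

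For (c), estimate $Z^\alpha fZ^\gamma g$ in $L^\infty\times L^2$ if $|\alpha|\le k-2$. Otherwise $|\gamma|\le1$, and we use $L^\infty_zL^2\times L^2_zL^\infty$. The statements about $\|\cdot\|_{*,k}$ hold because at most one factor in a Leibniz expansion carries more than $k-2$ derivatives. Those about $\|\cdot\|_{1,k}$ then follow from the first inequality and (b).

For (d), $\nabla(\ff\cdot n)$ is a combination of $\dv\ff$, $Z\ff$ and $\ff$.
\end{proof}

\begin{lem}\label{ell}
Let $(O,\kappa)$ be $(\cC,\beta^{-2})$ or $(V,1)$. Suppose that $g$ has mean zero, that $\psi\in H^1_{loc}(O)$ is smooth up to $\Gamma$ on each side with $\|\nabla\psi\|_{k;O}<\infty$, and that
\[
\int_O(\kappa\nabla\psi-\ff)\cdot\nabla\phi=\int_\Gamma g\phi\qquad\text{whenever }\nabla\phi\in L^2(O).
\]
Then $\|\nabla\psi\|_{k;O}\ls\|\ff\|_{k;O}+|g|_{k-1/2}$.
\end{lem}
\begin{proof}
For $k=0$ take $\phi=\psi$ and use the Poincar\'e inequality near $\Gamma$. For $|\alpha|=k$ take $\phi=(Z^\alpha)^*Z^\alpha\psi$, which has no jump on $\Gamma$. After integration by parts, each commutator term on the left contains a factor bounded by $\|\nabla\psi\|_{k-1;O}+\|\ff\|_{k;O}$. The claim follows by induction.
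\end{proof}

For $O=V$ and $\ff=0$, let $\cL g$ be the mean-zero trace of $\psi$, and put $\cL1=0$. This Neumann-to-Dirichlet operator is a self-adjoint pseudodifferential operator of order $-1$ \cite[Chapter 7]{Ta}. It commutes with $\p_3$, and $\langle\cL g,g\rangle\simeq|g|_{-1/2}^2$ for $g$ of mean zero.

On the two-torus $\Gamma$ we use the following properties of Bony's paraproduct $T_f$, for real $f$; see \cite[Chapters 5 and 6]{Me}:
\begin{gather}
|T_fg|_r\ls|f|_\infty|g|_r\quad(r\in\mathbb R),\qquad |fg-T_fg|_r\ls|g|_\infty|f|_r\quad(r>0),\label{para}\\
\big|\langle\p^\alpha T_fg,\p^\alpha g'\rangle-\langle\p^\alpha g,\p^\alpha T_fg'\rangle\big|\ls\|f\|_{W^{1,\infty}}|g|_{|\alpha|-3/2}|g'|_{|\alpha|+1/2}.\label{adj}
\end{gather}

The next lemma is the common source of our energy identities. On $\Gamma$ we have $Z_1=Z_2=0$ and $Z_4=\p_s$.

\begin{lem}\label{weak}
Let $f=\dv(\Sigma'+\Theta\otimes e_3)$ in $\Omega$ and $\Sigma'n=-g$ on $\Gamma$. Let $M(y_h)$ be a smooth positive diagonal matrix, $|\alpha|=j$ and $\xi=Z^\alpha v$. Then
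\[
\int_\Omega\Big(MZ^\alpha(M^{-1}f)\cdot\xi+Z^\alpha\Sigma':\nabla\xi+MZ^\alpha(M^{-1}\Theta)\cdot\p_3\xi\Big)+\langle Z^\alpha g,\xi\rangle=\mathrm{Err}.
\]
Here $\mathrm{Err}=0$ if $j=0$. Otherwise $|\mathrm{Err}|$ is bounded by a constant times each of
\[
\big(\|\Sigma'\|_{j-1}+|g|_{j-3/2}\big)\|v\|_{1,j},\qquad \big(\|\Sigma'\|_j+|g|_{j-1/2}\big)\|v\|_{1,j-1}.
\]
\end{lem}
\begin{proof}
Test the equation with $M^{-1}(Z^\alpha)^*(M\xi)$. This operator commutes with $\p_3$, so $\Theta$ produces no error. The errors have the form $\int_\Omega F\,Z^\gamma\Sigma'\,(\xi,\nabla\xi)$ or $\int_\Gamma F\,\p^\gamma g\,\xi$, with $|\gamma|<j$. This gives the first bound. Moving one derivative off $\xi$ gives the second.
\end{proof}

\begin{lem}\label{korn}
We have $\|v\|_{H^1}^2\ls\int_\Omega S(v):\nabla v+\|v\|_0^2$. For a smooth solution satisfying \eqref{mom}, with $\eta$ small in $W^{1,\infty}$, the last term can be omitted when $v=u$ or $v=u_t$. It can be replaced by $\|u\|_0^2\|u_t\|_0^2$ when $v=u_{tt}$.
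\end{lem}
\begin{proof}
The first statement is the trace-free Korn inequality \cite{Da}. Conformal Killing fields are polynomials, so the periodic ones are independent of $y_3$. They are therefore spanned by translations and the rotation about $e_3$. By compactness, $\|v\|_0^2$ can be replaced by $|\int\varrho v|^2+|\int\varrho\,y\wedge v|^2$.

Let $\mathbf k$ be one of these rigid fields. The stress is symmetric, so
\[
\frac d{dt}\int_\Omega\varrho u\cdot\mathbf k(X)=-\frac12\int_{\Gamma(t)}|\bH|^2\,\bn\cdot\mathbf k .
\]
The tensor $\bH\otimes\bH-\frac12|\bH|^2I$ is symmetric and divergence free. Hence the right side equals its flux against $\mathbf k$ through $\{|x_h|=R\}$ for all large $R$. Separation of variables gives $w=O(R^{-2})$. The constant part of the tensor has zero flux, and the part linear in $w$ exerts no axial torque. Thus the flux tends to zero, and \eqref{mom} persists.

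It follows that $\int\varrho\,\p_t^ju=0$, that $\int\varrho X\wedge u=\int\varrho X\wedge u_t=0$, and that $\int\varrho X\wedge u_{tt}=-\int\varrho u\wedge u_t$. Replacing $X$ by $y$ produces a small error, which is absorbed.
\end{proof}

\begin{prop}\label{local}
Smooth compatible data with $\|\eta_0\|_{W^{1,\infty}}$ small generate a unique smooth solution of \eqref{lag}--\eqref{phi} on an interval $[0,T_*]$. The time $T_*$ depends only on a bound for $\|\eta_0\|_{H^4}+\|u_0\|_{H^3}$.
\end{prop}
\begin{proof}
This is the usual Lagrangian construction for a viscous gas, with one additional boundary term. For $l\ge2$, consider on $(0,T)$ the spaces
\[
\mathbb E^l=L^2_tH^{2l}(\Omega)\cap H^l_tL^2(\Omega),\qquad \mathbb F^l=L^2_tH^{2l-3/2}(\Gamma)\cap H_t^{l-3/4}L^2(\Gamma).
\]
The problem $\varrho v_t-\dv(\mathbb A(\nabla\eta_0)\nabla v)=f$, $(\mathbb A(\nabla\eta_0)\nabla v)n=g$ is the parabolic Lam\'e traction problem on $X_0(\Omega)$. It satisfies the complementing condition by Korn's inequality. By \cite{So}, $v\mapsto(f,g,v(0))$ is an isomorphism from $\mathbb E^l$ onto the compatible triples in $\mathbb E^{l-1}\times\mathbb F^l\times H^{2l-1}$.

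The remaining terms of \eqref{lag} are $(\mathbb A(\nabla\eta)-\mathbb A(\nabla\eta_0))\nabla u$, a stress $F_0(\nabla\eta)$, and $pN$. If $u\in\mathbb E^l$, then $\eta=\eta_0+\int_0^tu$ lies in $H^{j+1}_tH^{2l-2j}$ for $0\le j\le l$. Differentiate \eqref{phi} in time and use elliptic regularity. This shows that $pN\in H^1_tH^{2l-3/2}\cap H^l_tH^{1/2}$, with locally Lipschitz dependence on $u$. Thus $\eta$ and $pN$ have more time regularity than $\mathbb E^l$ and $\mathbb F^l$ require. For iterates with the same initial time derivatives, their differences gain a positive power of $T$. The contraction principle gives a unique local solution in each $\mathbb E^l$. We let $T_*$ be the time obtained for $l=2$.

On $[0,T_*]$, $\nabla u$ is bounded and $\nabla\eta$ is Lipschitz. By the Moser inequalities, the localized parabolic estimate in $\mathbb E^l$ is then linear in the highest norms, with constants controlled by the $\mathbb E^{l-1}$ norm. Induction on $l$ and Gronwall's inequality, using $\eta_t=u$, show that the solution stays smooth on all of $[0,T_*]$.
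\end{proof}

\section{A priori estimates}\label{apr}

In this section we consider a smooth solution on $[0,T]$, with data as in Theorem \ref{thm1}. All lemmas about it are stated under the assumption
\begin{equation}\label{ass}
E_{total}(T)\le\delta,\qquad \eps\le\delta,
\end{equation}
where $\delta$ is small, independently of $T$. By Lemma \ref{calc} and \eqref{exp},
\[
\|\eta\|_{L^\infty}+\|\nabla\eta\|_{L^\infty_7}\ls\delta,\qquad \|(U,\widetilde\eta)\|_{L^\infty_1}\ls\delta\jt^{-1/2}.
\]
From now on $k\in\{5,95\}$. Put $Y_5=0$ and $Y_{95}=\|\eta\|_{1,96}$, and define
\[
\Lambda=\|\nabla u\|_{L^\infty_1}+\cD_5^{1/2}+\delta\jt^{-1},\qquad
\cN_k=\delta\jt^{-1/2}\cE_k^{1/2}+\Lambda Y_k,\qquad \cR_k=\cD_k^{1/2}+\cN_k .
\]
H\"older's inequality gives $[f^{1-\theta}g^\theta]_{(1-\theta)\sigma+\theta\sigma'}\le[f]_\sigma^{1-\theta}[g]_{\sigma'}^\theta$. Since $\|\nabla u\|_{L^\infty_1}^2\ls\|\nabla u\|_3\|\nabla u\|_{1,3}$, we obtain
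\begin{equation}\label{Lam}
[\Lambda]_1+[\cR_5]_{5/4}\ls\delta,\qquad \cR_5\ls\Lambda .
\end{equation}

On either side of $\Gamma$, for $j\le k+1$, we have the product rules
\begin{equation}\label{prod}
\|F(\nabla\eta)f\|_j\ls\|f\|_j+\|f\|_{L^\infty}Y_k,\qquad
\|F_0(\nabla\eta)f\|_j\ls\delta\|f\|_j+\|f\|_{L^\infty}Y_k .
\end{equation}
For $k=95$ this is Lemma \ref{calc}(a). For $k=5$ all derivatives of the coefficient are bounded; by Lemma \ref{calc}(c), this case even extends to $j\le9$. When $j\le k$, the coefficient may also depend on $Z\nabla\eta$. The same rules hold for $|F(\p\eta)f|_{j-1/2}$, $1\le j\le k+1$.

If $\dv(\beta^{-2}\sa\nabla\psi-\ff)=0$ on one side of $\Gamma$, then on that side
\begin{equation}\label{flux}
\|\nabla\psi\|_{L^\infty}\ls\|\nabla\psi\|_3+\|\ff\|_3+\|\ff\|_{L^\infty}.
\end{equation}
Indeed, Lemma \ref{calc}(b),(d) bound $Z\psi$ and the normal component of the flux in $L^\infty$.

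In $V$, the equations $\dv_xw=0$ and $\curl_xw=0$ determine $N\cdot\p_nw$ and $N\times\p_nw$. Hence
\begin{equation}\label{nw}
\nabla w=F(\nabla\eta)Zw\qquad\text{in }V.
\end{equation}
Apply Lemma \ref{ell} to \eqref{phi}, with $\ff=(I-\sa)\nabla\varphi$, and use \eqref{prod} and \eqref{nw}. For $1\le j\le k+1$ this gives
\begin{equation}\label{wV}
\|\nabla\varphi\|_{j;V}+\|w\|_{1,j-1;V}\ls|N_3|_{j-1/2}+\|w\|_{L^\infty(V)}Y_k .
\end{equation}
For $k=5$ it holds up to $j=9$. In particular,
\begin{equation}\label{wV2}
\|w\|_{L^\infty_1(V)}\ls\|w\|_{4;V}\ls\delta\jt^{-3/4},\qquad \|\nabla\varphi\|_{L^\infty_5(V)}\ls\delta,\qquad \|\nabla\varphi\|_{96;V}\ls Y_{95}.
\end{equation}
Thus, for $j\le k$, the coefficients in \eqref{prod} may also depend on $\nabla\varphi$, or on $\p\varphi$ on the boundary.

Finally, let $W=(w,\fw,\p_3\eta,\widetilde\eta,1_\Omega U)$ on $\cC$. The preceding bounds give $\|W\|_{L^\infty_1}\ls\delta\jt^{-1/2}$ and $\|W\|_{k;\cC}\ls\cE_k^{1/2}+\delta\jt^{-1/2}Y_k$. We call an expression $Q=F(\nabla\eta)(W,ZW)(W,ZW)$ a \emph{quadratic term}. By Lemma \ref{calc}(a) and \eqref{prod},
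\begin{equation}\label{quad}
\|Q\|_{k-1;\cC}\ls\cN_k,\qquad \|Q\|_{L^\infty}\ls\delta^2\jt^{-1}.
\end{equation}

\subsection{Estimate of the total pressure and the vacuum field}
We first show that the viscous dissipation controls $q$ and the vacuum field. This will also reduce the force on the interface to a linear operator. Define
\[
r=2\mu\chi\frac{N\cdot N_t}{|N|^2},\qquad \omega_*=2\chi\frac{N\times N_t}{|N|^2},\qquad
G=\begin{cases}q-\nu\dv_xu+r&\text{in }\Omega,\\ p&\text{in }V.\end{cases}
\]
Both $r$ and $\omega_*$ have the form $F(Z\eta)Zu$.

\begin{lem}\label{Lp}
We have
\begin{gather}
\|G\|_{1,k-1;\cC}+\|(w,\p_3w)\|_{k-1;V}\ls\cR_k,\label{p1}\\
\|q\|_{L^\infty}+\|(G,\nabla G)\|_{L^\infty(\cC)}+\|w\|_{L^\infty_1(V)}\ls\Lambda,\label{p2}\\
\|q\|_k+|(pN,\p_3\varphi)|_{k-1/2}+|(N_3,\p_3N_3)|_{k-3/2}\ls\cR_k,\label{p3}\\
\big|pN-h^2(\cL\p_3N_3)\,n\big|_{k-1/2}\ls\delta\cR_k+\cN_k.\label{p4}
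\end{gather}
\end{lem}
\begin{proof}
Let $\mathcal P$ be the left side of \eqref{p1}. Steps 1--3 are carried out first for $k=5$. In that case $Y_5=0$, so \eqref{p2} is not needed. Step 4 then proves \eqref{p2}, after which Steps 1--3 apply to $k=95$.

\emph{Step 1: derivatives along $\fw$.} We claim that, for $f=\widetilde\eta$ and for $f=\p_3\eta$,
\begin{equation}\label{hardy}
\|\fw\cdot\nabla f\|_{k-1;\cC}\ls\delta\mathcal P+\cN_k,\qquad
\|\fw\cdot\nabla f\|_{L^\infty}\ls\delta^2\jt^{-1}+\delta\|w\|_{L^\infty(V)}.
\end{equation}
In $V$ this follows from \eqref{prod}. In $\Omega$, $\fw\cdot\nabla f$ is a quadratic term plus $\chi\fw_n\p_zf$, where $\fw_n=\fw\cdot n$. By \eqref{divw}, $\fw_n$ is continuous across $\Gamma$, so
\[
\fw_n(z)\,\p_zf=\fw_n(-z)\,\p_zf+(z\p_zf)\int_{-1}^1(\p_z\fw_n)(\theta z)\,d\theta .
\]
The first term involves $\fw$ only in the vacuum, and \eqref{prod} applies again. In the second, $\p_z\fw_n$ is a combination of $\fw$ and $Z\fw$. The average in $\theta$ is bounded on $L^2$ and on $L^\infty$, and it commutes with $\p_s$, $\p_3$ and $z\p_z$. Hence the second term obeys \eqref{quad}. This proves \eqref{hardy}.

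\emph{Step 2: the transmission problem.} Let $\omega=\curl_xu$ and $(\nabla_xu)_{ij}=\p_{x_j}u_i$. From $N_t=(\dv_xu\,I-\nabla_xu^\top)N$ we get
\[
S_x(u)N=\nu(\dv_xu)N+\mu\,\omega\times N-2\mu N_t .
\]
The normal and tangential parts of the condition $S_x(u)N=(q-p)N$ therefore say that
\begin{equation}\label{jump}
G\text{ is continuous across }\Gamma,\qquad (\omega-\omega_*)\times N=0\ \text{ on }\Gamma .
\end{equation}
The momentum equation in $\Omega$ and $\curl_xw=0$ in $V$ give
\begin{equation}\label{force}
\beta^{-2}\nabla_xG=\p_3w+\big((w-\p_3\eta)\cdot\nabla_x\big)w+1_\Omega b^{-2}\big(\nabla_xr-\rho u_t-\mu\curl_x\omega\big).
\end{equation}
Here we used $(e_3+w)\cdot\nabla_x=\p_3+(w-\p_3\eta)\cdot\nabla_x$. Differentiating $\fw=J(\nabla X)^{-1}w$ shows that
\[
\sC^\top\p_3w=\p_3\fw+J^{-1}\sC^\top\big(\fw\cdot\nabla\p_3\eta-w\,\p_3J\big).
\]
By \eqref{divw} and \eqref{jump}, both $\p_3\fw$ and $1_\Omega\sC^\top\curl_x(b^{-2}(\omega-\omega_*))$ are divergence free on $\cC$. Multiplying \eqref{force} by $\sC^\top$ and taking the divergence, we obtain
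\begin{equation}\label{trans}
\dv\big(\beta^{-2}\sa\nabla G-\sC^\top(R_1+1_\Omega R_2)\big)=0\qquad\text{on }\cC,
\end{equation}
where
\begin{align*}
R_1&=J^{-1}\fw\cdot\nabla\p_3\eta-J^{-1}w\,\p_3J+\big((w-\p_3\eta)\cdot\nabla_x\big)w,\\
R_2&=b^{-2}\big(\nabla_xr-\rho u_t-\mu\curl_x\omega_*\big)+\mu\nabla_xb^{-2}\times(\omega-\omega_*).
\end{align*}

The first term of $R_1$ is covered by \eqref{hardy}. The second is quadratic in $\Omega$, and has the form $F_0(\nabla\eta,Z\nabla\eta)w$ in $V$. The third is quadratic: in $\Omega$ it equals $(J^{-1}-1)\p_3w$, and in $V$ we use \eqref{nw}. Finally, $R_2=F(\nabla\eta,Z\nabla\eta)(u_t,\nabla u,Z\nabla u)$, so $\|R_2\|_{k-1}\ls\cR_k$ and $\|R_2\|_{L^\infty}\ls\Lambda$. Put $\beta^{-2}(\sa-I)\nabla G$ into the source and apply Lemma \ref{ell}. This yields
\begin{equation}\label{gradG}
\|\nabla G\|_{k-1;\cC}\ls\cR_k+\delta\mathcal P .
\end{equation}

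\emph{Step 3: the vacuum field.} By \eqref{force}, \eqref{gradG} and the Poincar\'e inequality in $y_3$,
\[
\|\widetilde w\|_{k-1;V}\ls\|\p_3w\|_{k-1;V}\ls\cR_k+\delta\mathcal P .
\]
Since $\nabla\varphi=w+\nabla\eta^\top w$, the same bound holds for $\nabla\widetilde\varphi$.

To treat the average, note that $\fw\cdot\nabla X_h=Jw_h=\p_3\eta_h$ in $\Omega$. Averaging in $y_3$ gives
\[
(I+\nabla_h\overline\eta_h)\,\overline\fw_h=-\overline{\fw\cdot\nabla\widetilde\eta_h}.
\]
The field $\overline\fw_h$ is divergence free. Lemma \ref{calc}(b),(d) and \eqref{hardy} therefore give
\[
|\overline{N_3}|_{k-3/2}\ls\|\overline\fw_h\|_{k-1}\ls\delta\mathcal P+\cN_k .
\]
Now average \eqref{phi}, and apply Lemma \ref{ell} with $\ff=\overline{(I-\sa)\nabla\varphi}$ and $g=\overline{N_3}$. We get $\|\nabla\overline\varphi\|_{k-1;V}\ls\delta\mathcal P+\cN_k$.

Lastly, $|G|\ls|w|$ in $V$, so $\|G\|_{0;\cC}\ls\|w\|_{0;V}+\|\nabla G\|_{0;\cC}$. Altogether $\mathcal P\ls\cR_k+\delta\mathcal P$, which is \eqref{p1}.

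\emph{Step 4: pointwise bounds.} By \eqref{p1} with $k=5$ and \eqref{wV2}, we have $\|G\|_{L^\infty}+\|w\|_{L^\infty_1(V)}\ls\cR_5\ls\Lambda$. This bounds $q$. It also gives $\|R_1\|_{L^\infty}\ls\Lambda$. Applying \eqref{flux} to \eqref{trans} bounds $\nabla G$, and \eqref{p2} follows.

\emph{Step 5: boundary values.} Estimate \eqref{p3} follows from \eqref{p1}, \eqref{p2}, \eqref{prod} and Lemma \ref{calc}(b),(d). Here we use the definition of $G$, the identity $\nabla\p_3\varphi=\p_3(\nabla X^\top w)$, and \eqref{divw}.

Next, \eqref{prod} gives $|p(N-n)|_{k-1/2}\ls\delta\cR_k+\cN_k$. By \eqref{geo} and \eqref{wV},
\[
|p-h^2\p_3\varphi|_{k-1/2}\ls\delta\jt^{-1/2}|w|_{k-1/2}+|w|_\infty|\eta|_{k+1/2}\ls\delta\cR_k+\cN_k ;
\]
for $k=5$ we used $|w|_\infty\ls\cR_5$. The function $\p_3\varphi-\cL\p_3N_3$ is the trace of a solution of the problem in Lemma \ref{ell}, with $g=0$ and
\[
\ff=\p_3\big((I-\sa)\nabla\varphi\big)=F_0(\nabla\eta,Z\nabla\eta)(w,\p_3w).
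\]
Its $H^{k-1/2}$ norm is thus $\ls\|\ff\|_{k-1;V}\ls\delta\cR_k+\cN_k$. These three bounds give \eqref{p4}.
\end{proof}

\subsection{Estimate of $\cE_k$}
With Lemma \ref{Lp} in hand, commutators involving $q$ or the vacuum field can be absorbed by the dissipation. Commutators involving $\p_3\eta$ cannot be absorbed, and the weight $\sM$ prevents them from appearing.

\begin{lem}\label{LE}
There is a functional $\widehat\cE_k\simeq\cE_k$ such that
\begin{equation}\label{en}
\frac d{dt}\widehat\cE_k+c\,\cD_k\le C\cN_k^2 .
\end{equation}
Moreover,
\begin{equation}\label{lip}
\|\nabla u_t\|_{L^\infty}\ls\Lambda,\qquad \|\nabla u\|_{L^\infty_1}\ls\|u\|_{1,4}+\|u_t\|_3+\|\nabla\eta\|_{*,9}.
\end{equation}
\end{lem}
\begin{proof}
Near $\Gamma$ we have $S(v)n=\mu\p_nv+(\lambda+\mu)(n\cdot\p_nv)n+F\,Zv$. Hence $\nabla v$ is a combination of $S(v)n$ and $Zv$ throughout $\Omega$. Lemma \ref{calc}(b),(d) and \eqref{lag} give
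\[
\|\Sigma n\|_{L^\infty_1}\ls\|\Sigma\|_4+\|u_t\|_3,\qquad \|\Sigma_tn\|_{L^\infty}\ls\|\Sigma_t\|_3+\|u_{tt}\|_2\ls\cD_5^{1/2}.
\]
Since $\Sigma=S(u)+F_0(\nabla\eta)\nabla u+F_0(\nabla\eta)$, we obtain \eqref{lip}.

\emph{Step 1: the plasma.} By \eqref{exp},
\[
\Sigma=S(u)-q\sK+\mathcal Q+\sM\p_3\eta\otimes e_3,\qquad \mathcal Q=F_0(\nabla\eta)(\nabla u,q)+F_0(U)U .
\]
Lemma \ref{Lp} gives $\|\mathcal Q\|_k\ls\delta\cR_k+\cN_k$. The last term of \eqref{qt} satisfies the same bound.

For $|\alpha|\le k$, use Lemma \ref{weak} with $v=u$, $M=\sM$ and $\Theta=\sM\p_3\eta$. Add to it $Z^\alpha$ of \eqref{qt}, tested with $(b^2+\varpi)^{-1}Z^\alpha q$. The terms $Z^\alpha q\,\sK:\nabla Z^\alpha u$ cancel. The commutators with $\varrho$, $\sK$ and $b^2+\varpi$ are $O((\|q\|_k+\|u_t\|_k)\|u\|_{1,k-1})$, after at most one integration by parts. Therefore
\begin{equation}\label{e1}
\begin{aligned}
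&\frac12\frac d{dt}\int_\Omega\Big(\varrho|Z^\alpha u|^2+\frac{|Z^\alpha q|^2}{b^2+\varpi}+\sM Z^\alpha\p_3\eta\cdot Z^\alpha\p_3\eta\Big)\\
&\qquad+\int_\Omega S(Z^\alpha u):\nabla Z^\alpha u+\langle Z^\alpha(pN),Z^\alpha u\rangle=O(\mathcal B_\alpha),
\end{aligned}
\end{equation}
where $\mathcal B_\alpha=\cR_k\big(\delta\cR_k+\cN_k+1_{\alpha\ne0}\|u\|_{1,k-1}\big)$.

\emph{Step 2: the interface.} The boundary term vanishes unless $Z^\alpha=\p^\alpha$ on $\Gamma$. By \eqref{p4} it then equals
\[
h^2\langle\cL\p^\alpha\p_3N_3,\p^\alpha(n\cdot u)\rangle+O(\mathcal B_\alpha).
\]
Indeed, commuting $\p^\alpha$ with $n$ and $\cL$ costs $|\p_3N_3|_{k-3/2}|u|_{k-1/2}$, and nothing if $\alpha=0$. We may replace $n$ by $m$, because $|(m-n)\cdot u|_{k+1/2}\ls\delta\cR_k+\cN_k$. Next,
\[
\p_tN_3=-\p_3(m\cdot u)+\p_su\wedge\p_3\eta+\p_s\widetilde\eta\wedge\p_3u .
\]
By \eqref{para}, the last two terms can be written as $A_1+A_2$, with
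\[
|A_1|_{k-1/2}\ls\delta\jt^{-1/2}\cD_k^{1/2},\qquad |A_2|_{k+1/2}\ls|\p u|_\infty|\eta|_{k+3/2}\ls\delta\cR_k+\cN_k .
\]
Pair $\p^\alpha A_1$ with $\cL\p^\alpha N_3$ using $|N_3|_{k-1/2}\le\cE_k^{1/2}$. Pair $\p^\alpha A_2$ with it using $|N_3|_{k-3/2}\ls\cR_k$. We conclude that
\[
\langle\p^\alpha(pN),\p^\alpha u\rangle=\frac{h^2}2\frac d{dt}\langle\cL\p^\alpha N_3,\p^\alpha N_3\rangle+O(\mathcal B_\alpha).
\]

Sum \eqref{e1} over $\alpha$, and use Lemma \ref{korn} together with $\|u\|_{1,k-1}\le\iota\|u\|_{1,k}+C_\iota\|u\|_{H^1}$. Then add a large multiple of the identity for $\alpha=0$. For each $\iota>0$ we obtain a functional $e\simeq\|(u,q,\p_3\eta)\|_k^2+|N_3|^2_{k-1/2}$ such that
\begin{equation}\label{e2}
e'+c\|u\|_{1,k}^2\le(\iota+C_\iota\delta)\cD_k+C_\iota\cN_k^2 ,
\end{equation}
with $c$ independent of $\iota$.

\emph{Step 3: time derivatives.} Differentiate \eqref{phi} in time, and apply Lemma \ref{ell} with $\ff=(I-\sa)\nabla\varphi_t-\sa_t\nabla\varphi$ and $g=\p_tN_3$. At order $5$ this gives $\|\nabla\varphi_t\|_{5;V}\ls\|u\|_{1,5}\le\delta$. Then \eqref{flux} gives $\|\nabla\varphi_t\|_{L^\infty}\ls\Lambda$. Applying Lemma \ref{ell} at order $k$, and at order $1$ after a second differentiation, we get
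\[
\|\nabla\varphi_t\|_{k;V}\ls\|u\|_{1,k}+\Lambda Y_k,\qquad \|\nabla\varphi_{tt}\|_{1;V}\ls\|(u,u_t)\|_{1,5}.
\]
On $\Gamma$, the relations $w\cdot\p X=\p\varphi$ and $w\cdot N=-N_3$ determine $w$. Hence $pN=F_0(\p\eta,\p\varphi)$. With $\Sigma^{(j)}=\p_t^j(\Sigma-S(u))$, the product rules, \eqref{ass} and \eqref{lip} now give
\begin{equation}\label{dt}
\begin{aligned}
\|\Sigma^{(1)}\|_k+|\p_t(pN)|_{k-1/2}&\ls\delta\|u_t\|_{1,k}+\|u\|_{1,k}+\Lambda Y_k,\\
\|\Sigma^{(2)}\|_1+|\p_t^2(pN)|_{1/2}&\ls\delta\|u_{tt}\|_{1,1}+\|(u,u_t)\|_{1,5}.
\end{aligned}
\end{equation}
Apply Lemma \ref{weak}, with $M=I$ and $\Theta=0$, to the first two time derivatives of \eqref{lag}. Lemma \ref{korn} and the same interpolation as before yield functionals $e_1\simeq\|u_t\|_k^2$ and $e_2\simeq\|u_{tt}\|_1^2$ with
\[
e_1'+c\|u_t\|_{1,k}^2\ls\|u\|_{1,k}^2+\cN_k^2,\qquad e_2'+c\|u_{tt}\|_{1,1}^2\ls\|(u,u_t)\|_{1,k}^2 .
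\]
Add a small multiple of the first inequality and a smaller multiple of the second to \eqref{e2}. Then choose $\iota$ small, and finally $\delta$. This proves \eqref{en}.
\end{proof}

\subsection{Estimate of $Y_{95}$}
The bound for $A_2$ used one more derivative of $\eta$ than time integration of $\cD_{95}^{1/2}$ provides. We recover it by testing with the displacement.

\begin{lem}\label{LY}
We have $\cE_{95}\ls\eps^2\jt$, $Y_{95}\ls\eps\jt$ and $[\cR_{95}]_0\ls\eps$.
\end{lem}
\begin{proof}
Let $k=95$, and drop this subscript. Use Lemma \ref{weak} with $|\alpha|=k+1$, $\xi=Z^\alpha\eta$, $M=I$, $\Sigma'=\mathbb A\nabla u-q\sC$ and $\Theta=b^2w$. By \eqref{p3}, the error is $O(\cR Y)$. So is the inertial term, because $\|u_t\|_{k+1}\ls\cD^{1/2}$.

\emph{The plasma.} Lemma \ref{calc}(a) gives
\[
\|Z^\alpha(\mathbb A\nabla u)-\mathbb A\nabla\xi_t\|_0+\|Z^\alpha(q\sC)-\sC Z^\alpha q\|_0\ls\cR,\qquad
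\|Z^\alpha J-\sC:\nabla\xi\|_1\ls Y .
\]
Since $|\p_t\mathbb A|\ls\Lambda$, the viscous term is $\frac12\frac d{dt}\int\mathbb A\nabla\xi:\nabla\xi+O(\cR Y)$. In the pairing of $Z^\alpha q$ with $Z^\alpha J-\sC:\nabla\xi$, move one derivative off $q$. The pressure and tension terms become
\[
\int_\Omega Z^\alpha(-q,\,b^2w)\cdot Z^\alpha U+O(\cR Y).
\]
By \eqref{exp}, the linear part of $(-q,b^2w)$ defines the positive quadratic form
\[
\varpi(J-1)^2+b^2|\p_3\eta-(J-1)e_3|^2
\]
in $U$. The sum of these integrals over $\alpha$ is therefore at least $c\|U\|_{k+1}^2-C\|U\|_k^2\ge-C\cE$.

\emph{The interface.} Put $K=|N_3|_{k+1/2}$. By \eqref{wV}, $|(w,p,\p\varphi)|_{k+1/2}\ls K+\Lambda Y$. The operator $\mathbf T=n+T_{m-n}$ commutes with $\p_3$. By \eqref{geo}, \eqref{para} and \eqref{p2},
\[
|pN-h^2\mathbf T\p_3\varphi|_{k+1/2}\ls\delta\jt^{-1/2}K+\Lambda Y,\qquad
|N_3+\mathbf T\cdot\p_3\eta|_{k+1/2}\ls\delta\jt^{-1/2}Y .
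\]
By \eqref{adj}, moving $\mathbf T$ onto $\eta$ costs $|\p_3\varphi|_{k-1/2}|\eta|_{k+3/2}\ls\cR Y$. Integrating by parts in $y_3$, we find
\[
\langle\p^\alpha(pN),\p^\alpha\eta\rangle=h^2\langle\p^\alpha\varphi,\p^\alpha N_3\rangle+O\big(\delta\jt^{-1/2}KY+\cR Y\big).
\]
Lemma \ref{ell} gives $|\p(\varphi-\cL N_3)|_{k+1/2}\ls\delta K+\Lambda Y$. Also $|[\p^\alpha,\cL]N_3|_{1/2}\ls\cE^{1/2}$. Hence
\[
\sum_{|\alpha|=k+1}\langle\p^\alpha\varphi,\p^\alpha N_3\rangle\ge cK^2-C(\cE+\cR^2).
\]
The term $\delta\jt^{-1/2}KY$ is handled by Young's inequality, since $\delta\jt^{-1}Y^2\le\cR Y$.

We also have $\frac d{dt}\|\eta\|_{1,k}^2\ls\cR Y$. Integrating in time and using Korn's inequality, we arrive at
\begin{equation}\label{Yin}
Y(t)^2\ls\eps^2+\int_0^t\big(\cR Y+\cR^2+\cE\big)\,d\tau .
\end{equation}

\emph{Conclusion.} Set
\[
\mathsf E=\sup_{t\le T}\jt^{-1}\Big(\cE(t)+\int_0^t\cD\Big),\qquad \mathsf Y=\sup_{t\le T}\jt^{-2}Y(t)^2 .
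\]
By \eqref{Lam}, $\int_0^t\cN^2\ls\delta^2(\mathsf E+\mathsf Y)\jt$. Thus \eqref{en} gives $\mathsf E\ls\eps^2+\delta^2\mathsf Y$, and so $\int_0^t\cR^2\ls(\eps^2+\delta^2\mathsf Y)\jt$. Now \eqref{Yin} gives
\[
\mathsf Y\ls\eps^2+\delta^2\mathsf Y+(\eps^2+\delta^2\mathsf Y)^{1/2}\mathsf Y^{1/2}.
\]
Therefore $\mathsf E+\mathsf Y\ls\eps^2$, and the lemma follows.
\end{proof}

\subsection{Estimate at the intermediate order}
We now interpolate between the two orders and use the damping of $q$. Put
\[
\delta_1=\eps^{1/15}\delta^{14/15}+\delta^2 ,
\]
so that $\eps\le\delta_1\ls\delta$.

\begin{lem}\label{LI}
We have
\begin{gather}
\big[\|(u,u_t)\|_{1,11}+\|u_{tt}\|_1+\|(q,\dv_xu)\|_{1,10}+|\nabla u|_{10}\big]_{7/6}\ls\delta_1,\label{i1}\\
\|(\eta,u)\|_{1,11}+\jt^{2/3}\big(\|U\|_{11}+\|q\|_{1,10}\big)\ls\delta_1,\qquad \big[\|q\|_{1,4}\big]_{5/4}\ls\delta .\label{i2}
\end{gather}
\end{lem}
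\begin{proof}
Note that $11=\frac{14}{15}\cdot5+\frac1{15}\cdot95$. Interpolating between \eqref{ass} and Lemma \ref{LY}, and using \eqref{p1}, we obtain
\[
\big[\|(u,u_t)\|_{1,11}+\|u_{tt}\|_1+\|G\|_{1,10}\big]_{7/6}\ls\delta_1,\qquad \|U\|_{11}\ls\delta_1\jt^{-2/3}.
\]
Since $7/6>1$, integration in time bounds $\|(\eta,u)\|_{1,11}$.

Substituting $\nu\dv_xu=q+r-G$ into \eqref{qt} gives \eqref{damp}. Write it as $q_t+d_0q=g$, with $d_0=(b^2+\varpi)/\nu$. We have $d-d_0=F_0(q,\p_3\eta)$. For $j=4$ and $j=10$, Lemma \ref{calc}(c) and \eqref{ass} give
\[
\|g\|_{1,j}\ls\|G\|_{1,j}+\|u\|_{1,j+1}+\delta\|q\|_{1,j}.
\]
Multiplication by $e^{-td_0}$ has norm at most $Ce^{-ct}$ for $\|\cdot\|_{1,j}$. Convolution with $e^{-ct}$ is bounded for $[\cdot]_\sigma$, and it turns a bound in $[\cdot]_\sigma$ into the pointwise rate $\jt^{1/2-\sigma}$. Duhamel's formula thus gives all the bounds for $q$, and with them the bound for $\dv_xu$.

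On $\Gamma$, the quantities $\dv_xu$ and $\omega\times N=\omega_*\times N$ determine $N\cdot\p_nu$ and $N\times\p_nu$ up to tangential derivatives. Hence $\nabla u=F(\nabla\eta)(\p u,\dv_xu)$ there, and
\[
|\nabla u|_{10}\ls(1+|\nabla\eta|_{10})\big(\|u\|_{1,11}+\|\dv_xu\|_{1,10}\big).
\]
The last factor is integrable in time. Gronwall's inequality gives $|\nabla\eta|_{10}\ls1$, which completes \eqref{i1}.
\end{proof}

\subsection{Estimate of $E_2$ and of $\nabla\eta$}
This subsection treats the boundary layer. We begin with a scalar linear estimate.

\begin{lem}\label{model}
Let $\kappa\in C^\infty(\overline D)$ be positive, and let $\Delta_h\xi_t+\kappa\p_3^2\xi=f$ in $\Omega$. Then
\[
\sup_{t\le T}\jt^{1/4}\|\nabla_h\p_3\xi\|_0+\big[\|\p_3^2\xi\|_0\big]_{3/4}\ls
K:=\|\xi(0)\|_{H^3}+\big[\|f\|_0\big]_{3/4}+\big[|\p_n\p_3\xi_t|_0\big]_{7/6}.
\]
\end{lem}
\begin{proof}
Let $v=\p_3\xi$. Testing with $\kappa^{-1}\Delta_h\xi$ and with $\p_3v$ gives
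\begin{align*}
\frac12\frac d{dt}\int_\Omega\kappa^{-1}|\Delta_h\xi|^2+\|\nabla_hv\|_0^2&=\int_\Omega\kappa^{-1}f\Delta_h\xi+\langle v,\p_nv\rangle,\\
\frac12\frac d{dt}\|\nabla_hv\|_0^2+\int_\Omega\kappa|\p_3v|^2&=\int_\Omega f\p_3v+\langle v,\p_nv_t\rangle .
\end{align*}
Integration in time gives $|\p_nv|_0\ls K$. Since $\overline v=0$, the trace and Poincar\'e inequalities give
\[
|v|_0^2\ls\|v\|_0\big(\|v\|_0+\|\nabla_hv\|_0\big)\ls\jt^{-1/2}\big(\|\nabla_hv\|_0^2+\jt\|\p_3v\|_0^2\big).
\]
By Young's inequality, $L=\int\kappa^{-1}|\Delta_h\xi|^2+\jt\|\nabla_hv\|_0^2$ therefore satisfies
\[
L'+c\jt\|\p_3v\|_0^2\le\frac{L}{4\jt}+C\big(\jt\|f\|_0^2+K^2\jt^{-1/2}+\jt^{3/2}|\p_nv_t|_0^2\big).
\]
Multiply by $\jt^{-1/4}$ and integrate. The result is
\[
\jt^{-1/4}L(t)+\int_0^t\langle\tau\rangle^{3/4}\|\p_3v\|_0^2\,d\tau\ls K^2\jt^{1/4},
\]
which implies the claim.
\end{proof}

\begin{lem}\label{LB}
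We have $E_2\ls\delta_1$ and $[\|\p_3^2\eta\|_9]_{3/4}\ls\delta_1$. Moreover,
\begin{equation}\label{b1}
\jt^{1/4}\|\nabla\p_3\eta\|_9+\jt^{-1/4}\|\nabla^2\eta\|_9+\|\nabla\eta\|_{*,9}\ls\delta_1 .
\end{equation}
\end{lem}
\begin{proof}
\emph{Step 1: reduction.} By \eqref{exp}, the momentum equation reads
\[
\mu\dv(\sa\nabla u)+\sM\p_3^2\eta=\varrho u_t+\sC\nabla\big(q-(\lambda+\mu)\dv_xu\big)-\p_3\big(\vartheta qe_3+F_0(U)U\big).
\]
Recall that multiplication by $F(\nabla\eta)$ is bounded for $\|\cdot\|_9$. By Lemma \ref{LI}, the right side is $O(\delta_1)$ in $[\|\cdot\|_9]_{7/6}$. For its last term we used
\begin{equation}\label{UU}
\|U\|_{L^\infty_1}\|U\|_{10}\ls\delta\delta_1\jt^{-7/6}.
\end{equation}

Let $a_*=1+\chi(n\cdot\sa n-1)$. Since $n\cdot\sa n=|N|^2/J$, we have $a_*-1=F_0(Z\eta,J-1)$. Thus $\|a_*-1\|_{1,9}\ls\delta$ by \eqref{ass}. Near $\Gamma$ the normal--normal entry of $\sa-a_*I$ vanishes. Consequently $\dv(\sa\nabla u)-a_*\Delta_hu$ is a sum of terms of the forms
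\[
F(\nabla\eta)(\nabla u,Z\nabla u),\qquad F(\nabla\eta)\nabla^2\eta\,Zu,\qquad F(\nabla\eta)(Z\nabla\eta,\nabla a_*)\nabla u .
\]
Integrating the bound for $E_2$ in \eqref{ass} gives $\|\nabla^2\eta\|_9\ls\delta\jt^{1/4}$. By Lemma \ref{calc}(b),(c), the norms $\|\cdot\|_9$ of the three terms are bounded by constant multiples of
\[
\|u\|_{1,10},\qquad \delta\jt^{1/4}\|u\|_{1,10},\qquad \delta\|\nabla u\|_9^{1/2}\|\nabla u\|_{1,9}^{1/2}.
\]
These are $O(\delta_1)$ in $[\cdot]_\sigma$ for $\sigma=7/6$, $11/12$ and $23/24$, respectively. We have shown that
\begin{equation}\label{red}
\mu\Delta_hu+a_*^{-1}\sM\p_3^2\eta=f,\qquad \big[\|f\|_9\big]_{11/12}\ls\delta_1 .
\end{equation}
The Neumann estimate on each cross-section and induction on $j$ also give
\begin{equation}\label{neu}
\|\nabla^2v\|_j\ls\|\Delta_hv\|_j+|\nabla v|_{j+1}+\|v\|_{1,j+1}.
\end{equation}

\emph{Step 2: the oscillation.} Rewrite \eqref{red} as
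\[
\mu\Delta_hu+\sM\p_3^2\eta=f':=a_*f+\mu(1-a_*)\Delta_hu .
\]
Then $[\|f'\|_9]_{3/4}\ls\delta_1+\delta E_2\ls\delta_1$. We prove by induction on $j\le9$ that
\[
\sup_{t\le T}\jt^{1/4}\|\nabla_h\p_3\eta\|_j+\big[\|\p_3^2\eta\|_j+\|\nabla^2u\|_j\big]_{3/4}\ls\delta_1 .
\]
Apply Lemma \ref{model} to each component of $Z^\alpha\eta$, $|\alpha|=j$. The Neumann data are controlled by \eqref{i1}. The commutators $[Z^\alpha,\Delta_h]u$ and $[Z^\alpha,\sM]\p_3^2\eta$ vanish for $j=0$. For $j\ge1$ they are bounded in $L^2$ by $\|\nabla u\|_{1,j-1}+\|\p_3^2\eta\|_{j-1}$, which the induction hypothesis controls. This bounds the terms containing $\eta$. The equation and \eqref{neu} then bound $\nabla^2u$, completing the induction.

In particular $E_2\ls\delta_1$. Integration in time and \eqref{i2} give the first two bounds in \eqref{b1}. Lemma \ref{calc}(b) then yields
\[
\|\nabla\widetilde\eta\|_{*,9}^2\ls\|\nabla\p_3\eta\|_9\,\|\nabla\eta\|_{1,9}\ls\delta_1^2 .
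\]

\emph{Step 3: the average.} Average \eqref{red} and integrate by parts in $y_3$:
\[
\mu\Delta_h\overline u=\overline f+\sM\,\overline{\p_3(a_*^{-1})\,\p_3\eta}.
\]
Since $\p_3(a_*^{-1})=F(\nabla\eta)ZU$, the last term is controlled by \eqref{UU}. By \eqref{neu}, $[\|\nabla^2\overline u\|_9]_{11/12}\ls\delta_1$. Interpolating with \eqref{i1} gives
\[
\big[\|\nabla\overline u\|_{*,9}\big]_{25/24}\ls\delta_1 .
\]
This rate is integrable, so $\|\nabla\overline\eta\|_{*,9}\ls\delta_1$.
\end{proof}

\subsection{Estimate of $E_3$, $E_1$ and $E_0$}
The decay of the tension can now be inserted into the energy inequality of order $5$.

\begin{lem}\label{LD}
We have $E_0+E_1+E_3\ls\delta_1$.
\end{lem}
\begin{proof}
By \eqref{divw} and Lemma \ref{calc}(d), $|N_3|_{9/2}\ls\|\fw\|_5\ls\|(q,\p_3\eta)\|_5$. Also $\|\p_3\eta\|_5\ls\|\p_3^2\eta\|_5$. Lemmas \ref{LI} and \ref{LB} therefore give $[\cE_5^{1/2}]_{3/4}\ls\delta_1$. Multiply \eqref{en} by $\jt^2$, and recall that $\cN_5^2=\delta^2\jt^{-1}\cE_5$. We obtain
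\[
\jt^2\cE_5(t)+\int_0^t\langle\tau\rangle^2\cD_5\,d\tau\ls\eps^2+\int_0^t\langle\tau\rangle\cE_5\,d\tau\ls\delta_1^2\jt^{1/2}.
\]
Thus $E_3\ls\delta_1$. Next, by \eqref{b1},
\[
\|\p_3\eta\|_{L^\infty_1}^2\ls\|\p_3\eta\|_3\|\p_3\eta\|_{1,3}\ls\delta_1^2\jt^{-3/4}\jt^{-1/4}.
\]
Together with \eqref{i2}, this bounds $E_1$. The bound for $E_0$ follows from \eqref{i2}, \eqref{b1} and \eqref{lip}.
\end{proof}

\section{Closure of the estimates and proofs of Theorems \ref{thm1} and \ref{thm2}}\label{clo}

\begin{proof}[Proof of Theorem \ref{thm1}]
Lemmas \ref{LB} and \ref{LD} show that \eqref{ass} implies
\[
E_{total}(T)\le C_*\big(\eps^{1/15}\delta^{14/15}+\delta^2\big),
\]
with $C_*$ independent of $T$, $\eps$ and $\delta$. Take $\delta=A\eps$. First choose $A\ge1$ so large that $C_*A^{-1/15}\le1/4$ and $E_{total}(0)\le\delta/2$. Then choose $\eps_0$ so small that $C_*A\eps_0\le1/4$ and that Section \ref{apr} applies. Now \eqref{ass} improves to $E_{total}(T)\le\delta/2$. By continuity, $E_{total}\le A\eps$ on the maximal interval of existence $[0,T^*)$.

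Suppose that $T^*<\infty$. Treat \eqref{lag} and its time derivative as small perturbations of the stationary Lam\'e traction problem. For $j\le2$, elliptic regularity, the Moser inequality and \eqref{lip} give
\begin{align*}
\|u\|_{H^{j+2}}&\ls\|u_t\|_{H^j}+\|\eta\|_{H^{j+2}}+\|u\|_{H^1}+|pN|_{j+1/2},\\
\|u_t\|_{H^2}&\ls\|u_{tt}\|_0+\|u_t\|_{H^1}+\|u\|_{H^2}+\Lambda\|\eta\|_{H^2}+|\p_t(pN)|_{1/2}.
\end{align*}
The norm $|pN|_{5/2}$ is bounded by \eqref{wV}. Since $\cD_5\in L^1(0,T^*)$, the norm $\|u_t\|_{H^1}$ is bounded as well. The case $j=1$ and Gronwall's inequality thus bound $(\eta,u)$ in $H^3$. The second inequality and \eqref{dt} give $u_t\in L^2(0,T^*;H^2)$. The case $j=2$ then bounds $\eta$ in $H^4$. Proposition \ref{local} extends the solution beyond $T^*$, a contradiction. Hence the solution is global.

Estimate \eqref{r1} follows from the bound for $E_0$, and \eqref{r2} follows from the bound for $E_3$ and \eqref{wV2}. Estimate \eqref{r3} follows from \eqref{Lam}, \eqref{p1} and \eqref{i2} by summing over dyadic intervals.

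Finally, $\int_t^\infty\|u\|_{1,5}\,d\tau\ls\eps\jt^{-1/4}$. So $\eta$ converges in $\|\cdot\|_{1,5}$ at this rate. This gives \eqref{r4}, because $H^{11/2}(\Gamma)\subset C^4(\Gamma)$. By \eqref{r1}, the limit $X_\infty$ is Lipschitz-close to the identity. Since $U\to0$, it satisfies $\p_3X_\infty=e_3$ and $\det\nabla X_\infty=1$. It therefore has the stated form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
On $\Gamma$ let $\ell=(\nabla X)^{-1}(\nabla X)^{-\top}n$. Then
\[
\ell_t=-(\nabla X)^{-1}\big(\nabla_xu+\nabla_xu^\top\big)(\nabla X)^{-\top}n .
\]
By \eqref{bc}, the normal vector $(\nabla X)^{-\top}n$ is an eigenvector of $\nabla_xu+\nabla_xu^\top$. Hence $\ell_t$ is parallel to $\ell$, and $\ell/(\ell\cdot n)=\ell_0$ for all $t$.

The left side of this identity has the form $F(\nabla\eta)$, and $F(\nabla\overline\eta)$ does not depend on $y_3$. The trace and interpolation inequalities therefore give
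\[
0<|\widetilde{\ell_0}|_0\le|F(\nabla\eta)-F(\nabla\overline\eta)|_0\ls|\nabla\widetilde\eta|_0\ls\|\widetilde\eta\|_{L^2}^{1/4}\|\widetilde\eta\|_{H^2}^{3/4}\ls\|U\|_{L^2}^{1/4}\|\eta\|_{H^2}^{3/4}.
\]
Now $|U|\simeq|(\rho-\varrho,\bB-be_3)|$. By \eqref{r2} and \eqref{b1}, $\|U\|_{L^2}\ls\eps\jt^{-3/4}$ and $\|\eta\|_{H^2}\ls\eps\jt^{1/4}$. Inserting either upper bound into the last display gives the asserted lower bound for the other factor.
\end{proof}

\end{document}
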